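\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\begin{document}
\title{Packing trees of linear maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show, by a guided random greedy method, that there is a constant $c>0$ such that any trees $T_1,\dots,T_n$ of maximum degree at most $cn$, where $T_i$ has $i$ vertices, decompose $K_n$. Thus the tree packing conjecture of Gy\'arf\'as holds for trees of linear maximum degree. The best earlier bound was $cn/\log n$.
\end{abstract}

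\section{Introduction}

Our subject is a conjecture made by Gy\'arf\'as in 1976 \cite{GL}:
\begin{quote}
Let $T_1,\dots,T_n$ be trees, where $T_i$ has $i$ vertices. Then $K_n$ is an edge-disjoint union of copies of $T_1,\dots,T_n$.
\end{quote}
Gy\'arf\'as and Lehel \cite{GL} settled the case of stars and paths. Bollob\'as \cite{Bol} packed the smallest $\lfloor n/\sqrt2\rfloor$ trees, and Janzer and Montgomery \cite{JM} the largest $\Omega(n)$. For bounded degrees, B\"ottcher, Hladk\'y, Piguet and Taraz \cite{BHPT} proved an approximate version, and Joos, Kim, K\"uhn and Osthus \cite{JKKO} the exact one for large $n$. For degrees up to $cn/\log n$, the approximate version is due to Ferber and Samotij \cite{FS} and the exact one to Allen, B\"ottcher, Clemens, Hladk\'y, Piguet and Taraz \cite{A6}. A proof of the whole conjecture is claimed in the preprint \cite{CCG}. Later papers, such as \cite{Cis}, still treat the statement as a conjecture, and we make no use of that claim.

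There are two obstacles at degree $n/\log n$, both discussed in \cite{A6}. A random packing procedure is no longer concentrated at every vertex. Moreover, a dense random graph need not contain even one copy of a spanning tree of larger degree \cite{KSS}. A linear degree bound is proposed in \cite{JM} as a next step for the approximate problem. Here we solve the exact problem under such a bound.

\subsection{The result}

A family of graphs \emph{packs} into $G$ if $G$ contains edge-disjoint copies of its members.

\begin{thm}\label{main}
There is a $c>0$ such that, for every $n$, any trees $T_1,\dots,T_n$ with $|V(T_i)|=i$ and $\Delta(T_i)\le cn$ pack into $K_n$.
\end{thm}

\begin{rem}
Our constant is small, and we do not prove the full conjecture. A spanning star uses all the edges at its centre, so the unrestricted conjecture for large $n$ would imply it for every $n$.
\end{rem}

The method comes from the work of H\"aggkvist and Johansson on orthogonal latin rectangles \cite{HJ}. They guide a greedy process by weights. A weight is killed when its point becomes unavailable, and is otherwise divided by its probability of survival. The weights are then martingales, even if each step follows them only approximately. We use this device twice, on vertices to embed one tree and on edges to pack many.

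We also borrow the tracking of degrees and codegrees in a random packing from \cite{ABHP}, the completion by leaves along an orientation from \cite{ABCT}, the covering of all edges outside a small set from \cite{JKKO}, and the idea of a parity correction from \cite{A6}. Three further ingredients appear to be new. We let the process fail at a few vertices, and repair these with the trees of largest degree. We give each nearly spanning tree a private dominating set. Finally, we absorb a leftover graph by routing paths through its $2$-factors.

\subsection{Trees, hosts and weights}

We write $|T|$ for the order of $T$, and $e(\cdot)$ for the number of edges of a graph or a family. The notation $a\ll b$ means that $a$ is positive and sufficiently small in terms of $b$. The neighbour of a leaf is its \emph{parent}. In a rooted tree, $x^-$ is the predecessor of $x$. A path in a tree is \emph{bare} if its inner vertices have degree two.

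A \emph{state} on a set of $N$ vertices is a symmetric function $p(u,v)\ge0$ with $p(v,v)=0$. Put
\[
d(u)=\sum_vp(u,v),\qquad d(u,w)=\sum_vp(u,v)p(v,w),\qquad e(p)=\frac12\sum_ud(u).
\]
In analogy with \cite{HJ}, we call $p$ \emph{$(\sigma,P,\eta)$-good} if
\begin{itemize}
\item[(A)] $p\le P$;
\item[(B)] $d(u)=(1\pm\sigma/100)N$ for every $u$;
\item[(C)] for every $u$, all but at most $\eta N$ vertices $w$ have $d(u,w)=(1\pm\sigma/100)N$.
\end{itemize}
A graph on $N$ vertices is \emph{$(\rho,\tau)$-typical} if every vertex has degree $(1\pm\tau)\rho N$, and has $(1\pm\tau)\rho^2N$ common neighbours with all but at most $\sqrt N$ vertices.

\subsection{The guided packing process}

The first lemma rounds a good state to a random copy of a tree. Its precision $\theta$ may be far smaller than the errors in (B) and (C).

\begin{lem}\label{one}
Let $1/N\ll\eta\ll\sigma,\theta,1/P\le1$. Let $p$ be $(\sigma,P,\eta)$-good, and let $T$ be a tree with $|T|\le(1-\sigma)N$ and $\Delta(T)\le\eta N$.
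\begin{itemize}
\item[(a)] $T$ embeds in the support of $p$, with any one vertex at any prescribed position.
\item[(b)] There is a random copy of $T$ which contains each pair $uv$ with probability at most $(1+\theta)e(T)p(u,v)/e(p)$, and in which each $v$ has expected degree at least $(1-\theta)e(T)d(v)/e(p)$.
\end{itemize}
\end{lem}

Iterating it gives an almost perfect packing.

\begin{lem}\label{many}
Let $1/n\ll c\ll\sigma,\e\le1$, $\sigma\le\rho\le1$ and $1\le D\le cn$. Let $G$ be a $(\rho,\sigma/400)$-typical graph on $n$ vertices. Let $\cT$ consist of at most $n$ trees, of order at most $(1-\sigma)n$ and maximum degree at most $D$, with
\[
\e n^2/2\le e(G)-e(\cT)\le4\e n^2 .
\]
Then $\cT$ packs into $G$ so that at most $D^2/n$ vertices meet more than $10\e n$ unused edges.
\end{lem}

\subsection{Spanning trees and absorbers}\label{pools}

Let $r=10^4$ and $V=V(K_n)$. A \emph{pool} of size $m$ consists of disjoint sets $Q_1,\dots,Q_m$ of $3r$ vertices and edge-disjoint graphs $S_1,\dots,S_m$. Here $S_i$ is the clique on $Q_i$ together with one edge from each other vertex to $Q_i$, and $S=\bigcup S_i$ is required to have maximum degree at most $n/r$.

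For $m\le n/(4r)$ a pool can be drawn at random. Colour $V$ evenly by $\mathbb Z_3$, with $r$ vertices of each colour in each $Q_i$. If $w\notin Q_i$ has colour $j$, the $r$ edges from $w$ to the vertices of colour $j+1$ in $Q_i$ form a \emph{bundle}. The bundles are disjoint. Choose one edge from each, uniformly and independently. The degree bound holds with probability $1-o(1)$.

\begin{lem}\label{span}
Let $1/n\ll\delta\ll\xi\le r^{-2}$. Take a pool of size $m\le\delta n$ and a graph $F$, edge-disjoint from $S$, with $\Delta(F)\le n/r^2$. Then any $m$ trees of order at most $n$ and maximum degree at most $\delta n$ pack into $K_n-F$ so that their union has maximum degree at most $\xi n$.
\end{lem}

\begin{lem}\label{absorb}
Let $1/n\ll c\ll\e\ll\gamma\ll\beta\ll\alpha\ll\delta_0\ll1$. Let $U_1,U_2\subset V$ be disjoint sets of size $u=32\lfloor\gamma n/32\rfloor$, let $U=U_1\cup U_2$, and let $B$ be the complete bipartite graph between them. Suppose that $G\supset B$ is a graph on $V$ of minimum degree at least $(1-3\alpha)n$, that $G[U_1]$ has minimum degree at least $(1-3\alpha)u$, and that each vertex outside $U$ has at least $\gamma u$ neighbours in each $U_a$.

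Let $\cA$ consist of one tree of each order in $[\beta n,2\beta n]$, and of $\lceil6\sqrt n\rceil$ further trees with at most $(1-\delta_0)n$ vertices and at least $\sqrt n$ leaves. Suppose that all have maximum degree at most $cn$.

Then there is an $A\subset G$ with $\Delta(A)\le3\beta n$ and
\[
s:=e(\cA)-e(A)\in[3\e n^2,4\e n^2]
\]
such that $\cA$ packs into $A\cup L$ whenever $L\subset K_n-A$ has $s$ edges and $\Delta(L)\le22\e n$.
\end{lem}

\subsection{Probabilistic and combinatorial preliminaries}

We write $\EE_t$ for expectation given the history up to time $t$. Freedman's inequality \cite{Fr} says that a martingale with $M^0=0$, increments at most $b$ in absolute value, and total conditional variance at most $v$ satisfies
\begin{equation}\label{freed}
\PP\{\max_t|M^t|\ge x\}\le2\exp\bigl(-x^2/(2v+2bx)\bigr).
\end{equation}
If adapted variables $X_t\in[0,b]$ have conditional means with sum at most $a$, then the usual exponential moment bound gives
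\begin{equation}\label{tail}
\PP\Bigl\{\sum X_t\ge x\Bigr\}\le(\mathrm ea/x)^{x/b}.
\end{equation}
Besides the theorems of Hall, Dirac (on Hamilton cycles) and Petersen (on $2$-factors), we use the following facts.
\begin{itemize}
\item[(F1)] A bipartite graph with two parts of size $k$ and minimum degree at least $k/2$ has a perfect matching.
\item[(F2)] A tree $T$ with at most $l$ leaves has at least $|T|/(k+1)-2l$ vertex-disjoint bare paths with $k$ edges \cite{Kr}.
\item[(F3)] A bipartite multigraph of maximum degree at most $M$ can be properly edge-coloured from any lists of size $M$ \cite{Gal}.
\item[(F4)] Given integers $t(v)$ with sum $e(H)$, the graph $H$ has an orientation with out-degrees $t(v)$ if $e(H[X])\le\sum_{v\in X}t(v)$ for all $X$ \cite{Hak}.
\end{itemize}
When nearly all the trees have small degree we use \cite[Theorem 8]{A6}, with the parameters $\delta=1/8$ and $d=1/4$.

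\begin{thm}[\cite{A6}]\label{old}
There are $c_0,\xi_0>0$ and $k_0$ such that the following holds for large $n$. Let $H$ have $n$ vertices and $\rho\binom n2\ge n^2/4$ edges, and let any $j\le k_0$ vertices have $(1\pm\xi_0)\rho^jn$ common neighbours. Let $\cT$ be a family of trees of order at most $n$ and maximum degree at most $c_0n/\log n$, at least $5n/8$ of which have order in $[n/8,7n/8]$. If $e(\cT)\le e(H)$, then $\cT$ packs into $H$.
\end{thm}

\section{The proof of Theorem \ref{main}}

We may assume that $n$ is large, since decreasing $c$ makes the hypothesis impossible for the other $n\ge2$. Fix constants
\[
1/n\ll c\ll\e\ll\gamma\ll\beta\ll\delta\ll\xi\ll\alpha\ll\delta_0\ll1.
\]

\subsection{Dividing the trees}

Suppose that at most $3\delta_0n$ trees have maximum degree above $n/\log^2n$. Lemma \ref{span}, with $F$ empty, packs them so that their union has maximum degree at most $\xi_0n/(10k_0)$. Theorem \ref{old} then packs the others into the complement.

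We may thus assume that there are more such trees. Each has more than $n/\log^2n$ leaves, so we can choose a subfamily $\cA$ as in Lemma \ref{absorb}. Let $\cS$ consist of the trees of order above $(1-\delta)n$. Among the trees outside $\cA\cup\cS$, let $\cC$ consist of $\lceil4cn\rceil$ with the largest maximum degrees. Divide the rest into $\cT_1$, those of order above $(1-\alpha)n$, and $\cT_2$. Let $D$ be the largest degree occurring in $\cT_1\cup\cT_2$. Every tree in $\cC$ has a vertex of degree at least $D$.

\subsection{Dividing the edges}

Draw a random pool of size $|\cS|$. Fix $U_1,U_2,B$ as in Lemma \ref{absorb}, with $U$ disjoint from the sets $Q_i$. Define $\rho$ by
\[
\rho\Bigl(\binom n2-u^2\Bigr)=e(\cT_1)+\e n^2,
\]
so that $\alpha\le\rho\le2.1\alpha$. Independently put each edge outside $B\cup S$ into $G_0$ with probability $\e$, into $G_1$ with probability $\rho$, or into neither. For edges in bundles, multiply the first two probabilities by $r/(r-1)$. This compensates exactly for the choice of $S$.

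Different bundles are independent, and $vw,vw'$ lie in one bundle only if $w,w'$ lie in the same $Q_i$. By \eqref{freed}, the following therefore hold with probability $1-o(1)$, and we fix such an outcome.
\begin{itemize}
\item $G_1$ is $(\rho,3\gamma)$-typical and $e(G_1)-e(\cT_1)=(\e+o(1))n^2$.
\item $G_0-U_1$ and $G_0-U_2$ are $(\e,c)$-typical, and $\Delta(G_0)\le2\e n$.
\item $G_0\cup G_1$ has maximum degree at most $2.2\alpha n$, and at most $2.2\alpha u$ inside $U_1$.
\item Each $v\notin U$ has at least $u/2$ edges to each $U_a$ outside $G_0\cup G_1\cup S$.
\end{itemize}
For each $v\notin U$ and each $a$, select $\lceil\gamma u\rceil$ of the last-mentioned edges. A random selection has maximum degree $O(\gamma n)$. Let $F$ consist of these edges, $G_0$, $G_1$, $B$ and the clique on $U_1$. By Lemma \ref{span}, pack $\cS$ into $K_n-F$ with maximum degree at most $\xi n$.

Let $G$ consist of the edges outside $G_0\cup G_1$ that are still unused. It satisfies the hypotheses of Lemma \ref{absorb}, which gives $A$ and $s$. The graph $G_2=G-A$ is obtained from the complement of $G_1$ by deleting at most $2\xi n$ edges at each vertex, so it is $(1-\rho,10\xi)$-typical. Since the trees have $\binom n2$ edges in all,
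\[
e(G_2)-e(\cT_2)=s+e(\cC)-e(G_0)-(\e+o(1))n^2\in[\e n^2/2,4\e n^2].
\]
Lemma \ref{many} packs $\cT_1$ into $G_1$, with $\sigma=\delta$, and $\cT_2$ into $G_2$, with $\sigma=\alpha$. Let $L_0$ be the graph of unused edges of $G_1\cup G_2$. At most $2D^2/n$ of its vertices have degree above $20\e n$.

\subsection{Repairing the exceptional vertices}

We embed the trees of $\cC$ one at a time in $G_0\cup L_0$, deleting used edges from $L_0$ as we go. Suppose that some $v$ still has degree above $20\e n$ in $L_0$. Choose $U_a$ containing at most half of its neighbours. Obtain $V'$ from $V\setminus U_a$ by removing $v$ and the at most $10\sqrt c\,n$ vertices that have lost $\sqrt c\,n$ or more edges of $G_0$. Let $X$ be the $L_0$-neighbourhood of $v$ in $V'$, so that $|X|\ge9\e n$, and let $N=|V'|+1$.

Define a state on $V'\cup\{v\}$ by giving weight $1/\e$ to the unused edges of $G_0[V']$, weight $N/|X|$ to the edges from $v$ to $X$, and weight $0$ to other pairs. The unused part of $G_0[V']$ has degrees $\e N+O(\sqrt c\,n)$. Its codegrees are $\e^2N+O(\sqrt c\,n)$, with at most $\sqrt n$ exceptions at each vertex. If $f(w)$ counts the neighbours of $w$ in $X$ in this graph, then expanding the square gives
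\[
\sum_{w\in V'}(f(w)-\e|X|)^2=O(\sqrt c\,n^3).
\]
As $d(v,w)=Nf(w)/(\e|X|)$, the state is $(\delta/2,1/\e,c^{1/3})$-good. By Lemma \ref{one}(a) we can embed the next tree with a vertex of degree at least $D$ at $v$. This lowers the degree of $v$ in $L_0$ by at least $D$.

After at most $(2D^2/n)\lceil n/D\rceil\le4cn$ trees we have $\Delta(L_0)\le20\e n$. Embed the rest of $\cC$ in the same way, without the vertex $v$. The unused edges of $G_0\cup L_0$ now form a graph $L$ with $\Delta(L)\le22\e n$, and $e(L)=s$ by counting. Hence $\cA$ packs into $A\cup L$. \qed

\section{The proof of Lemma \ref{one}}

Choose $\eta\ll\zeta\ll1/k\ll\omega\ll\sigma,\theta,1/P$. In this section implicit constants depend only on $\sigma$ and $P$. Put $\tau=\sigma/100$ and $\pi(v)=d(v)/(2e(p))$. A pair $u,w$ is \emph{exceptional} if it violates the estimate in (C).

\subsection{The construction of $y^j$}

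Root $T$ and list its vertices $x_1,x_2,\dots$ with predecessors first. In (a), the root $x_1$ is the given vertex and $\phi(x_1)$ is its given position. In (b), draw $\phi(x_1)$ from $\pi$. Let $y^1(v)=\one\{v\ne\phi(x_1)\}$.

Call $v$ \emph{saturated} once its weight $y(v)$ is at least $3/\sigma$. At step $j\ge2$, draw $\phi(x_j)$ from the distribution
\[
q^j(v)=\frac1{Z_j}\,p(\phi(x_j^-),v)\,y^{j-1}(v)\,\one\{v\text{ is not saturated}\},
\]
where $Z_j$ normalises. Then put
\begin{equation}\label{ydef}
y^j(v)=y^{j-1}(v)\frac{\one\{v\ne\phi(x_j)\}}{1-q^j(v)}.
\end{equation}
The process \emph{fails} as soon as more than $\zeta N$ vertices are saturated, or one of the estimates
\begin{equation}\label{lines}
\begin{aligned}
\sum_vp(u,v)y^j(v)&=d(u)\pm N^{2/3},\\
\sum_vp(u,v)y^j(v)p(v,w)&=d(u,w)\pm N^{2/3}
\end{aligned}
\end{equation}
is violated. After that no vertex is placed, $q^j=0$, and the weights stay constant. A run that does not fail embeds $T$ in the support of $p$.

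By induction, every step that is carried out has
\begin{equation}\label{basic}
Z_j=(1\pm O(\zeta))\,d(\phi(x_j^-)),\qquad q^j=O(1/N),\qquad y^j\le4/\sigma .
\end{equation}
Each $y^j(v)$ is a martingale. As only one vertex is killed at a time, a product of weights over a set $W$ is a supermartingale: its conditional mean changes by the factor $(1-\sum_Wq^j)/\prod_W(1-q^j)\le1$.

\subsection{The probability of failure}

The sums in \eqref{lines} are martingales with increments $O(1)$. By \eqref{freed}, they cause failure with probability at most $\exp(-N^{1/4})$.

While $v$ is unused and unsaturated, \eqref{ydef} gives
\[
\frac1{y^j(v)}=\frac1{y^{j-1}(v)}-\frac{p(\phi(x_j^-),v)}{Z_j}.
\]
Let $m_j\le\eta N$ be the number of successors of $x_j$. Since $Z_j\ge(1-2\tau)N$, the vertex $v$ can become saturated only if
\[
\Lambda(v):=\sum_jm_j\,p(\phi(x_j),v)\ge(1-0.4\sigma)N,
\]
where the sum is over the vertices that get placed.

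For $j\ge2$, \eqref{lines} shows that $\EE_{j-1}\,p(\phi(x_j),v)\le1+4\tau$ unless the pair $\phi(x_j^-),v$ is exceptional. Let $E(v)$ be the sum of $m_j$ over the steps where it is exceptional. Then
\[
\Lambda(v)\le P\eta N+(1+4\tau)(1-\sigma)N+PE(v)+M(v),
\]
where $M(v)$ is the sum of the martingale differences of the terms with $j\ge2$. Saturation thus requires $PE(v)\ge\sigma N/4$ or $M(v)\ge\sigma N/4$. By (C) we always have $\sum_vE(v)\le\eta N^2$, and $\EE M(v)^2\le P^2\sum m_j^2=O(\eta N^2)$. So the expected number of saturated vertices is $O(\eta N)$, and
\begin{equation}\label{fail}
\PP\{\text{failure}\}\le\zeta .
\end{equation}
This proves (a).

From now on the root is random, and we need two refinements. Any vertex of $T$ takes any given position with probability $O(1/N)$. Hence $\EE E(v)=O(\eta N)$, and
\begin{equation}\label{sat}
\PP\{v\text{ becomes saturated}\}=O(\eta)\quad\text{for every }v.
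\end{equation}
Next fix $j$ and $w$, and split $M(v)$ into the terms before, at and after step $j$. The event $\phi(x_j)=w$ has probability $O(1/N)$ given the earlier steps. The term at step $j$ is $O(\eta N)$. The later terms have second moment $O(\eta N^2)$ given the first $j$ steps. Thus $\EE[\one\{\phi(x_j)=w\}M(v)^2]=O(\eta N)$, and the argument for \eqref{fail} gives
\begin{equation}\label{joint}
\PP\{\phi(x_j)=w\text{ and failure}\}\le\zeta/N.
\end{equation}

\subsection{A mixing estimate}

Let $y$ be the weights at a time when the process has not failed. Put
\[
d_y(u)=\sum_vp(u,v)y(v),\qquad K(u,v)=p(u,v)y(v)/d_y(u).
\]
The Markov kernel $K$ is reversible with respect to the distribution $\pi_y$ proportional to $y\,d_y$. By \eqref{lines}, $\pi_y(v)=(1+o(1))y(v)\pi(v)$. If $u,w$ is not exceptional, then
\[
K^2(u,w)\ge\frac{(1-2\tau)\,y(w)}{(1+2\tau)^2N}\ge0.9\,\pi_y(w).
\]
Every row of $K^2$ is therefore within total variation distance $1/4$ of $\pi_y$, and every row of $K^{2h}$ is within $2^{-h}$. Also $K(u,v)\le2P\pi_y(v)$. Applying this bound to the last of $k$ steps, we obtain
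\begin{equation}\label{mix}
K^k(u,v)\le(1+\omega/2)\,y(v)\pi(v)\quad\text{for all }u,v.
\end{equation}

\subsection{The marginals}

Fix $i\le j$ and a host vertex $v$, and put $\psi(u)=\EE[\one\{\phi(x_i)=u\}\,y^j(v)]$. We claim that
\begin{equation}\label{psi}
\psi(u)\le(1+\omega)\pi(u).
\end{equation}
We may assume $u\ne v$, since $\psi(v)=0$. Let $x_{j_0},\dots,x_{j_l}=x_i$ be a path of ancestors, where $l$ is the smaller of $k$ and the depth of $x_i$. Write $v_0=\phi(x_{j_0})$ and $y=y^{j_0}$. For distinct $v_1,\dots,v_l,v$ we have
\begin{equation}\label{path}
\EE_{j_0}\Bigl[y^j(v)\prod_{h=1}^l\one\{\phi(x_{j_h})=v_h\}\Bigr]
\le(1+O(\zeta))^l\,y(v)\prod_{h=1}^l\frac{p(v_{h-1},v_h)\,y(v_h)}{d(v_{h-1})}.
\end{equation}
To see this, take conditional expectations backwards in time. At step $j_h$ the indicator is replaced by $q^{j_h}(v_h)$, which we bound using \eqref{basic}, and the weights already in the product change by a factor $1+O(k/N)$. At every other step the product of weights is a supermartingale.

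Sum \eqref{path} over all sequences with $v_l=u$. If $l=k$, histories that have failed by time $j_0$ contribute nothing. For the others, \eqref{mix} bounds the sum by $(1+\omega)y(u)y(v)\pi(u)$, and we use $\EE[y(u)y(v)]\le1$. If $l<k$, then $y\le1$ and $v_0$ has distribution $\pi$, which is stationary for the kernel $p(u,v)/d(u)$. In both cases \eqref{psi} follows.

Now let $x_i=x_{j+1}^-$. By \eqref{basic} and \eqref{psi},
\begin{equation}\label{up}
\PP\{\phi(x_i)=u,\ \phi(x_{j+1})=v\}\le(1+2\omega)\frac{p(u,v)}{2e(p)}.
\end{equation}
Since $y^j(v)$ is a bounded martingale, \eqref{fail} gives $\sum_u\psi(u)\ge1-O(\zeta)$. With \eqref{psi}, this implies $\sum_u|\psi(u)-\pi(u)|=O(\omega)$. Using \eqref{fail} and \eqref{sat} to discard failure and the saturation of $v$, we find
\[
\PP\{\phi(x_{j+1})=v\}\ge\sum_u\psi(u)\frac{p(u,v)}{d(u)}-O(\zeta/N)\ge(1-O(\omega))\pi(v).
\]
The last bound also holds for the root.

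Finally, condition on success. By \eqref{joint} the lower bound keeps its form, and by \eqref{fail} the bound \eqref{up} grows by a factor at most $1/(1-\zeta)$. Sum the upper bound over both orientations of all edges of $T$, and the lower bound over the vertices of $T$ weighted by degree. This gives (b). \qed

\section{The proof of Lemma \ref{many}}

Put $P=2/(\sigma\e)$ and choose $c\ll\eta\ll\theta\ll\sigma,\e$. Implicit constants may depend on $\eta,\theta,\sigma,\e$, but not on $c$ or $D$. Write $e(\cT)=(1-\kappa)e(G)$, so that $\kappa\ge\e$.

\subsection{The construction of $p^t$}

Let $p^0$ be $1/\rho$ on the edges of $G$ and $0$ elsewhere. After $t$ trees we have a state $p^t$, with statistics $d^t(v)$ and $d^t(v,w)$. Let $g^t(v)$ be the number of edges used at $v$. The increment of a statistic is its conditional mean, the \emph{drift}, plus a martingale difference. We say that the statistic has \emph{strayed} once the sum of these differences has exceeded $\eta n$ in absolute value. A vertex $v$ is \emph{bad} if $g(v)$ or $d(v)$ has strayed, or if $d(v,w)$ has strayed for more than $\eta n$ vertices $w\ne v$.

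We stop if more than $D^2/n$ vertices are bad. Otherwise we restrict $p^t$ to the vertices that are not bad. We show below that this restriction is $(\sigma/2,P,3\eta)$-good. Draw a copy of the next tree $T$ by Lemma \ref{one}(b), let $q(f)$ be the probability that it uses the edge $f$, and put
\[
p^{t+1}(f)=p^t(f)\frac{\one\{f\text{ is not used}\}}{1-q(f)}.
\]

\subsection{The state stays good}

We use induction on $t$. In each restriction used so far, the degrees were within $2\eta n$ of those of $p^0$. So each step had $q(f)\le(1+3\theta)\rho\,e(T)p^t(f)/e(G)$. For a surviving edge this means
\[
\frac1{p^{t+1}(f)}\ge\frac1{p^t(f)}-(1+3\theta)\frac{\rho\,e(T)}{e(G)}.
\]
Summing gives $1/p^{t+1}(f)\ge\rho(\kappa-3\theta)\ge1/P$. This is (A), and it also shows that $q=O(1/n)$. Condition (B) holds because $d^t(v)$ has no drift and at most $c^2n$ vertices are removed.

For (C), let $q(f,f')$ be the probability that both $f$ and $f'$ are used. For $w\ne v$, the drift of $d(v,w)$ in one step has absolute value
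\[
O\Bigl(\sum_x\bigl(q(vx,xw)+q(vx)q(xw)\bigr)\Bigr).
\]
Since $\sum_wq(vx,xw)\le Dq(vx)$, the sum of these bounds over all $w$ is $O(D)$. Over the whole process it is $O(Dn)$. Thus only $O(D)\le\eta n$ vertices $w$ accumulate a drift above $\eta n$. If $v$ is not bad, then $d(v,w)$ is within $2\eta n$ of its initial value for all but $2\eta n+1$ vertices $w$. As $G$ is typical, (C) follows.

\subsection{The number of bad vertices}

Let $b(v)$ be the degree of $v$ in the new copy. It is at most $D$ and has conditional mean $O(1)$. The statistics $g(v)$, $d(v)$ and $d(v,w)$ change by $O(1+b(v)+b(w))$. Their martingale differences therefore have size $O(D)$ and conditional variance $O(D)$. By \eqref{freed}, each strays with probability $\exp(-\Omega(n/D))$.

By Markov's inequality, and since $n/D\ge1/c$ is large, a vertex becomes bad with probability at most $\frac12(D/n)^2$. So with probability at least $1/2$ at most $D^2/n$ vertices ever become bad, and all the trees are packed.

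If $v$ never becomes bad, the lower bound in Lemma \ref{one}(b) gives
\[
g(v)\ge(1-3\theta)(1-\kappa)\deg_G(v)-\eta n.
\]
As $\kappa\deg_G(v)\le9\e n$, at most $10\e n$ edges at $v$ are unused. \qed

\section{The proof of Lemma \ref{span}}

By attaching paths we may assume that each tree has $n$ vertices. We embed the trees in turn. At the start of the $i$th tree $T$, an edge is \emph{blocked} if it is used or lies in $F$ or in some $S_j$ with $j\ne i$. A vertex is \emph{heavy} if it meets at least $\xi n/2$ used edges. At most $4\delta n/\xi$ vertices are heavy.

A vertex of $T$ of degree above two will be put either in $Q_i$ or at a vertex that is not heavy. The used degrees thus stay below $\xi n/2+4\delta n\le\xi n$. Consequently each vertex meets at most $2n/r$ blocked edges, and each vertex of $Q_i$ at most $3n/r^2$. Put $l=\lceil n/10\rceil$.

Suppose first that $T$ has fewer than $l$ leaves. By (F2) it has $l$ disjoint bare paths with two edges. Delete their middle vertices and embed the remaining forest greedily, avoiding heavy vertices and blocked edges. By (F1), the middle vertices can be matched to the $l$ unused vertices.

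Otherwise choose $l$ leaves, and let the weight of a parent be its number of chosen leaves. There are more than $3r$ such parents. Put $3r$ of largest weight on $Q_i$, and let $d$ be the least weight among them. Embed the other vertices, except for the chosen leaves, with predecessors first. Each goes to a uniformly random unused vertex that is not heavy and is joined by unblocked edges to its placed neighbours. At most one of those neighbours is outside $Q_i$, so there are at least $n/20$ choices.

Call $w$ \emph{poor} if the parents outside $Q_i$ that are joined to $w$ by blocked edges have total weight above $l/10$. Each of them is so joined with conditional probability at most $40/r$, and has weight at most $d$. By \eqref{tail}, the expected number of poor vertices is at most $n\exp(-n/(100d))$. This is at most $d$, because $n/d\ge1/\delta$. Fix an outcome with at most $d$ poor vertices.

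Attach each unused poor vertex as a leaf along its edge in $S_i$. This is possible since every parent in $Q_i$ has weight at least $d$. Each remaining leaf is now barred from at most $2n/r$ of the remaining vertices, and each remaining vertex from at most $l/10+3r\delta n$ leaves. So (F1) completes the embedding. \qed

\section{The proof of Lemma \ref{absorb}}

Choose $\e\ll\lambda\ll\mu\ll\gamma$ and put $m=\lfloor\beta n/20\rfloor$. The graph $A$ will consist of a \emph{reserve} $R$, of maximum degree $O(\gamma n)$, and of partial copies of the trees in $\cA$. Thus $s$ is the number of tree edges not yet embedded, minus $e(R)$. Since $e(L)=s$, the number of uncovered edges will equal the number of missing tree edges throughout the completion.

\subsection{Ordinary vertices}

The partial copies are embedded one after another, with predecessors first. An edge of $G$ is \emph{free} if it is neither used nor reserved. A vertex is now \emph{heavy} if it meets at least $\beta n$ used edges; at most $5\beta n$ vertices are heavy.

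Each tree has a \emph{zone} of at least $n/6$ vertices outside $U$. Unless we say otherwise, a tree vertex is \emph{ordinary}. It then goes to a uniformly random vertex of the zone that is not heavy, is unused by its tree, and is joined by free edges to its placed neighbours, of which there will be at most two.

The other placements will contribute $O(\gamma n)$ edges at each vertex. So the used degrees stay below $2\beta n$, every vertex has at least $(1-4\alpha)n$ free edges, and $\Delta(A)\le3\beta n$. An ordinary vertex of a tree of order at most $2\beta n$ has at least $n/7$ choices. The $\lceil6\sqrt n\rceil$ further trees have zone $V\setminus U$, and their ordinary vertices have at least $\delta_0n/2$ choices. Trees to which we give no task are embedded completely in this way.

Call a tree $T$ \emph{leafy} if it has at least $|T|/100$ leaves. There are two cases.

\subsection{Trees with many leaves}

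Suppose that at least half of the trees with orders in $[\beta n,2\beta n]$ are leafy. A leaf is \emph{pending at $v$} if it is not embedded and its parent is at $v$.

\begin{lem}\label{place}
Take $2m$ of these leafy trees, a zone $Z$ and a set $W\subset V$. Let $l,M\in[\e n,\gamma n]$ be integers with $l\le|W|/100$ and $ml\ge10M|W|$. The trees can be embedded, apart from at most $2l$ pending leaves each, so that exactly $M$ leaves are pending at each vertex of $W$ and none elsewhere. Only the parents of pending leaves fail to be ordinary.

If $W=V$, $l=\lceil\lambda n\rceil$ and $M=\lfloor\beta\lambda n/300\rfloor$, we can also ensure the following.
\begin{itemize}
\item[(i)] If $X\subset V$ and $1\le|X|\le22\e n$, then any $|X|$ trees own fewer than $M|X|/3$ of the leaves pending in $X$.
\item[(ii)] If $w\notin Z$ and $v\ne w$, then the trees that use $w$ own at most $M/3$ of the leaves pending at $v$.
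\end{itemize}
\end{lem}

\begin{proof}
Let the weight of a parent be its number of leaves. The parents in $T$ whose degree exceeds $400$ times their weight have total weight at most $|T|/200$. Divide the others into four classes, by their side of the bipartition and by whether their weight is at least $\sqrt n$. One class has weight at least $\beta n/800$. From it select parents of total weight between $l$ and $2l$. Sort the trees increasingly by their largest selected weight, and let $d$ be this weight for the $m$th tree.

Root each of the first $m$ trees at a non-leaf and embed it as follows. When its turn comes, a selected parent \emph{proposes} an independent uniform vertex $v\in W$. It is accepted if fewer than $M$ leaves are pending at $v$, the tree has not used $v$, and the edge to its predecessor (if any) is free. Then as many of its leaves become pending as the limit $M$ allows. If it is not accepted, it is ordinary. The parents accepted at one vertex have total degree at most $400(M+cn)$.

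Suppose that $v$ is below its limit when a tree is started, and consider a selected parent $z$. The probability that $v$ is taken before the turn of $z$ is at most $14\beta+2l/|W|$. The predecessor of $z$ is ordinary, so its edge to an unused $v$ fails to be free with probability at most $28\alpha$. Thus $z$ is accepted at $v$ with probability at least $1/(2|W|)$.

The weight $Y\in[0,d]$ accepted at $v$ from this tree therefore has conditional mean at least $5M/m$. Hence $\exp(-Y/d)$ has conditional mean at most $\exp(-3M/(md))$. By Markov's inequality, $v$ is still below its limit after $m$ trees with probability at most $\exp(-2M/d)$. With probability at least $0.9$ there are at most $10n\exp(-2M/d)$ such vertices.

Fill each of them with at most $\lceil M/d\rceil$ of the last $m$ trees. Each such tree is rooted there at a selected parent of weight at least $d$, and has pending leaves only at its root. There are enough trees, because $M/d\ge\e/c$ is large.

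It remains to show that (i) and (ii) hold with probability $1-o(1)$. For (i), put $x=|X|$. The weight proposed in $X$ by $x$ given trees has mean at most $2lx^2/n$, and is a sum of independent terms at most $cn$. By \eqref{tail}, it reaches $Mx/4$ with probability at most
\[
\Bigl(\frac{8\mathrm elx}{Mn}\Bigr)^{Mx/(4cn)}\le(x/n)^{10x}.
\]
There are at most $(\mathrm en/x)^{2x}$ choices of $X$ and the trees, so a union bound applies. Trees from the last $m$ add at most $cnx<Mx/12$.

For (ii), only the first $m$ trees matter. Suppose that one of them has $k$ selected parents. Its contribution is zero unless some parent proposes $w$, and is then at most the largest weight proposing $v$. These upper bounds are independent for different trees, and have mean at most $2lk/n^2$.

For the trees with weights at least $\sqrt n$ we have $k\le\sqrt n$, so the total mean is at most $\sqrt n$, and the terms are at most $cn$. For the other trees the total mean is at most $m(2l/n)^2\le M/100$, and the terms are at most $\sqrt n$. By \eqref{tail}, each of the two sums reaches $M/6$ with probability at most $n^{-3}$. A union bound over $v,w$ finishes the proof.
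\end{proof}

\subsubsection{The construction of $A$}

Split $V\setminus U$ evenly into zones $Z_1,Z_2$, and put $V_a=Z_a\cup U_a$. Give each $v\in V_a$ a set of $\lceil\mu n\rceil$ edges to $U_{3-a}$, its \emph{outlets}. For $v\notin U$ choose them at random, and for $v\in U$ take them from two edge-disjoint regular subgraphs of $B$. Then all outlets are distinct, and we may assume that at most $\sqrt\mu\,n$ of them lead to any one vertex. Let $R$ consist of $B$ and the outlets, so that $e(R)=u^2+O(\mu n^2)$.

For each $a\in\{1,2\}$ apply Lemma \ref{place} twice with zone $Z_a$, using $8m$ trees in all. The \emph{covering trees} have $W=V$ and the parameters for (i) and (ii); call their limit $M'$. The \emph{finishing trees} have $W=U_a$, $l=\lfloor u/100\rfloor$ and a limit $M$. Then
\[
s=2uM+2nM'-e(R).
\]
We choose $M=u/2+O(\mu n/\gamma)$ so that $s\in[3\e n^2,4\e n^2]$.

\subsubsection{Absorbing $L$}

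Orient $L$ arbitrarily and treat the vertices $w$ in turn. If $w\in V_a$, we use the covering trees with zone $Z_{3-a}$. Join an in-neighbour $v$ of $w$ to every such tree that avoids $w$ and still has a leaf pending at $v$. By (ii), these trees have at least $2M'/3-22\e n\ge M'/2$ leaves pending at $v$. A violation of Hall's condition would now contradict (i). So the in-neighbours can be matched to distinct trees, and we cover each arc into $w$ by a leaf.

Embed the remaining leaves of the covering trees greedily along the outlets of their parents. This is possible because at most $2M'$ outlets of a vertex get used, and a covering tree has only $O(\lambda n)$ vertices in $U$.

Direct the unused outlets of the vertices outside $U$ away from $U$. Let $B'$ be the unused part of $B$. It misses at most $2\sqrt\mu\,n$ edges at each vertex. To reach out-degree $M$, a vertex $v\in U$ needs out-degree
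\[
t(v)=\tfrac12\deg_{B'}(v)+b(v),\qquad|b(v)|\le u/20,
\]
in $B'$, and $\sum b(v)=0$ by counting. If $X\subset U$ and $|X|\le u$, then at least $u|X|/2$ edges of $B$ leave $X$, and hence at least $u|X|/4$ edges of $B'$. Applying this to $X$ or its complement, we see that at least $2|\sum_Xb(v)|$ edges of $B'$ leave any $X\subset U$. This implies the condition in (F4), so the orientation exists.

For each $a$, regard the leaves pending in $U_a$ as the edges of a bipartite multigraph between the finishing trees and $U_a$. Its maximum degree is $M$. Give a leaf pending at $v$ the list of the $M$ out-neighbours of $v$, and apply (F3). The lists lie in $V_{3-a}$, while the embedded parts of these trees lie in $V_a$. So the colouring completes the packing.

\subsection{Trees with few leaves}

Now suppose that at least half of the trees with orders in $[\beta n,2\beta n]$ are not leafy. By (F2), each of these has at least $\beta n/16$ disjoint bare paths $x_0\dots x_{11}$.

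For $2\le k\le9$, such a path provides a \emph{link of length $k$}. We put its \emph{ends} $x_2$ and $x_{2+k}$ at prescribed vertices of $U$, before the rest of the tree, and omit the vertices between them. All ends in one tree will be distinct. An ordinary vertex is adjacent to at most one end, so it has at most two placed neighbours when its turn comes.

\subsubsection{The construction of $A$}

Put $Z=V\setminus U$. By random sampling, choose
\begin{itemize}
\item a spanning subgraph $F$ of $G[U_1]$ with degrees $(0.98\pm0.0005)u$;
\item $\lceil\lambda n\rceil$ outlets from each vertex of $U_2$ to $Z$, at most $\lambda n$ leading to any one vertex;
\item $\lceil\mu n\rceil$ outlets from each vertex of $Z$ to $U_1$, at most $\sqrt\mu\,n$ leading to any one vertex.
\end{itemize}
Reserve these edges and $B$. We then make three preparations.

\emph{Switches.} A \emph{switch} for a pair $vv'$ is a pending leaf whose parent lies in $Z$ and is joined to both $v$ and $v'$ by edges reserved for it. Its tree must avoid $v$ and $v'$, and the pairs served by one tree must be disjoint. We make a switch for each of the $n-1$ consecutive pairs in some ordering of $V$, using the trees with at least $k=\lceil\sqrt n\rceil$ leaves.

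While at least $4k$ pairs are unserved, assign $2k$ disjoint ones to a new tree, and choose $k$ of its leaves. Embed the rest of the tree as usual, avoiding these pairs and the at most $4\sqrt n$ vertices that already meet $\sqrt n$ switch edges. For any pair, all but $8\alpha n$ vertices have free edges to both members. By averaging, each parent of chosen leaves has a permitted position with free edges to both members of at least half of the assigned pairs that are still unserved. Put it there, and turn its chosen leaves into switches.

Serve the last pairs, fewer than $4k$, by one tree each. This takes at most $6\sqrt n$ trees in all. It adds to $R$ a graph with $2(n-1)$ edges and maximum degree at most $4\sqrt n$.

\emph{Covering links.} Split $Z$ evenly into five zones and give each zone $m$ non-leafy trees. Each of these trees gets $\lceil200\mu n/\beta\rceil$ links of length $9$. Their ends are dealt out cyclically in $U_1$. The total number $\Lambda$ of these links is $O(\mu n^2)$, and each vertex is an end of at most $\sqrt\mu\,n$ of them.

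\emph{Finishing links.} Split $U_2$ into pairs $z_j,z_j'$, where $1\le j\le u/2$. Take $16$ blocks of $u$ further non-leafy trees, with zone $Z$, and assign $u/32$ of the indices $j$ to each block. For every $j$, each tree of its block gets one link from $z_j$ to $z_j'$. For $j\le h$, exactly $u/4$ of these $u$ links have length $2$. All other finishing links have length $3$. The integer $h$ is chosen so that
\[
s=9\Lambda+\tfrac32u^2-\tfrac14hu+(n-1)-e(R)\in[3\e n^2,4\e n^2].
\]
This is possible with $0<h<u/2$, since $e(R)=u^2+e(F)+O(\mu n^2)$.

\subsubsection{Covering the edges outside $U_1$ and $B$}

Let $L$ be given. Each switch uses one of its two edges. Changing this choice changes the parity of the uncovered degree exactly at the two vertices of its pair. The pairs form a spanning path, so any set of even size can be made the set of odd vertices. We set the switches so that, at each vertex, the number of uncovered edges outside $B$ has the same parity as the number of ends of covering links. In particular it is even outside $U_1$.

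Add the edges of $L[U_1]$ to $F$, and let $H$ be the graph of uncovered edges outside $F\cup B$. Then $e(H)\le2\mu n^2$ and $\Delta(H)\le2\sqrt\mu\,n$. We decompose $H$ into paths in two rounds.

First extend each edge inside $U_2$ by two outlets leading to distinct vertices of $Z$, and pair up the remaining edges at each vertex of $U_2$. Next extend each path obtained, and each edge inside $Z$, by two outlets leading to distinct vertices of $U_1$, and pair up the remaining edges at each vertex of $Z$. There are enough outlets because $\e\ll\lambda\ll\mu$, and the pairings exist by parity. Each resulting path has two distinct ends in $U_1$ and at most four inner vertices, all outside $U_1$.

Take these paths $Q$ in turn. One of the five zones is disjoint from $Q$. Among its $m$ trees, at most $\beta n/100$ have run out of links. Only $O(\sqrt\mu\,n)$ of them contain a vertex of $Q$, by the bound on $\Delta(H)$, the bound on ends and the rule below. So some tree disjoint from $Q$ has an unused link.

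Complete this link through $Q$, joining its ends to those of $Q$ by two paths in $F$, each with at least two edges. Choose the inner vertices of these two paths greedily. The rule is to avoid $Q$, the tree itself, and all vertices that have already been chosen $\sqrt\mu\,n$ times. This excludes $O(\sqrt\mu\,n)$ vertices, and only $O(\sqrt\mu\,n)$ edges of $F$ get used at any vertex. Any two vertices of $U_1$ therefore keep at least $0.9u$ common neighbours in $F$, and the choices are possible.

When $H$ is covered, complete the remaining covering links inside $F$ by the same rule.

\subsubsection{Routing the finishing links}

The uncovered edges are now those of $B$ and of a graph $F'$ on $U_1$ with degrees $(0.98\pm0.001)u$. All these degrees are even, by the setting of the switches. Put $l(v)=(u-\deg_{F'}(v))/2$, so that $l(v)\in[0.009u,0.011u]$. Counting edges gives
\[
u^2+e(F')=\tfrac32u^2-\tfrac14hu,\qquad\text{that is,}\qquad\sum_vl(v)=\tfrac14hu .
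\]
Thus $0.036u\le h\le0.044u$, and $l(v)\le h$. List each $v$ consecutively $l(v)$ times, and deal the list out cyclically to sets $W_1,\dots,W_h$. Each set gets $u/4$ distinct vertices. Put $W_j=\emptyset$ for $j>h$.

For $j=1,\dots,h$, remove from $F'$ a cycle with vertex set $U_1\setminus W_j$. Dirac's theorem applies, since the minimum degree on this set is at least $(0.979-0.25-0.088)u>3u/8$. What remains is regular of degree $u-2h$. By Petersen's theorem it splits into $2$-factors, which we index by $h<j\le u/2$.

Orienting all these cycles gives permutations $\pi_1,\dots,\pi_{u/2}$ of $U_1$, where $W_j$ is the set of fixed points of $\pi_j$. For each $j$ consider the $u$ \emph{routes}
\[
z_j\,v\,z_j'\quad(v\in W_j),\qquad z_j\,v\,\pi_j(v)\,z_j'\quad(v\in U_1\setminus W_j).
\]
Over all $j$, the routes decompose $B\cup F'$. For each $j$, they have the same lengths as the links from $z_j$ to $z_j'$.

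We must match links to routes so that no tree uses a vertex twice. This is the elementary row-by-row argument for thin latin rectangles in \cite{HJ}. Treat the indices of a block in turn, and suppose that $t<u/32$ of them are done. Each tree of the block contains at most $2t$ vertices of $U_1$, and each vertex of $U_1$ lies in at most $2t$ of these trees. A new route has at most two vertices in $U_1$, and a vertex of $U_1$ lies on at most two new routes.

So each tree conflicts with at most $4t<u/8$ routes, and each route with fewer than $u/8$ trees. Each length that occurs does so at least $u/4$ times. Applying (F1) to each length gives the matching, and completes the packing. \qed

\end{document}
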